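\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Fbar}{\overline F}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Fr}{\mathrm{Fr}}
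\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\title[Torsion values in characteristic $p$]{Torsion values in characteristic $p$:\\ inseparable division points and\\ relative Manin--Mumford}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the characteristic $p$ analogue of the relative Manin--Mumford conjecture for torsion of order prime to $p$. If a section generates an abelian scheme of relative dimension $g$ and takes such torsion values on a Zariski dense set, then the base has dimension at least $g$, up to a necessary correction for quotients defined over $\overline\FF_p$. There is no restriction on $p$, on the dimensions, or on the Newton polygon.

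The proof measures the inseparability of the tower of $p$-power division points of the section. Its main step is a statement of Ax--Schanuel type for torsors under nilpotent pro-infinitesimal group schemes.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and put $k=\overline\FF_p$. We study the points at which a section of an abelian scheme in characteristic $p$ becomes torsion. Varieties are integral. A point of an abelian variety is \emph{generating} if its multiples are Zariski dense. A section of an abelian scheme is generating if it is so on the geometric generic fiber.

\subsection{Context from characteristic $0$}
Let $\sigma$ be a generating section of an abelian scheme $\cA\to X$ of relative dimension $g$. An equation $N\sigma(x)=0$ imposes $g$ conditions on $x$. The relative Manin--Mumford conjecture \cite{Pink} predicts that, over $\mathbb C$,
\begin{equation}\label{rmm}
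\{x\in X:\sigma(x)\text{ is torsion}\}\text{ is Zariski dense}\quad\Longrightarrow\quad\dim X\geq g.
\end{equation}
The usual formulation, for a subvariety $X$ of an abelian scheme, is the case of the tautological section. The study of curves $X$ is due to Masser and Zannier, in a series of papers running from \cite{MZ1} to \cite{MZ2}. Gao and Habegger proved \eqref{rmm} in general \cite{GH}. Their proof uses o-minimal point counting, a height inequality, and Gao's analysis of the Betti map through the Ax--Schanuel theorem \cite{Gao}.

\subsection{The case of characteristic $p$}
For a subvariety of a single abelian variety, Hrushovski's Mordell--Lang theorem \cite{Hr} describes the torsion points of order prime to $p$. Pink--R\"ossler \cite{PR} and Scanlon \cite{Sc} then treated all torsion points. Unlikely intersections on curves have been studied in tori by Masser \cite{Ma} and in families of Drinfeld modules by Ghioca--Hsia \cite{GHs}. We know of no earlier form of \eqref{rmm} for general abelian schemes in characteristic $p$.

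The statement needs a correction. If $(X,\cA,\sigma)$ is defined over $k$, then $\sigma$ is torsion at every point of $X(k)$, whatever the dimensions. For $\cA$ of $p$-rank zero, the orders are even prime to $p$. Our main result says that this is the only correction.

\begin{mainthm}[Relative Manin--Mumford in characteristic $p$]\label{A}
Let $X$ be a variety over an algebraically closed field $k'\supseteq k$, and let $\sigma$ be a generating section of an abelian scheme $\cA\to X$ of relative dimension $g$. Suppose that $\sigma(x)$ has finite order prime to $p$ for a Zariski dense set of $x\in X(k')$. Then there exist
\begin{enumerate}
\item a variety $X_0$ over $k$ and an abelian scheme $\cA_0\to X_0$, of relative dimension $g_0\geq0$, with a section $\sigma_0$,
\item a variety $X'$ with dominant maps $X'\to X$ and $X'\to X_0\otimes_k k'$, the first generically finite, and
\item a surjective homomorphism $\cA_{X'}\to(\cA_0)_{X'}$ taking $\sigma$ to $\sigma_0$,
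\end{enumerate}
such that
\[\dim X-\dim X_0\ \geq\ g-g_0.\]
In particular, $\dim X\geq g$ unless a nonzero quotient of $(\cA,\sigma)$ comes from $k$ in this way.
\end{mainthm}

If $\dim X_0=0$, then $\sigma_0$ is both torsion and generating, so $g_0=0$. This gives the analogue of the Masser--Zannier theorem.

\begin{coro}
Suppose $X$ is a curve, $g\geq2$, and $\sigma$ is generating. Then $\sigma(x)$ has finite order prime to $p$ for only finitely many $x$, unless $(\cA,\sigma)$ is isogenous, over a cover of an open subset of $X$, to the pullback of a pair over a curve defined over $k$.
\end{coro}

In place of the Betti map we use the tower of $p$-power division points. For a field $K$, define $\pdeg K$ by $[K:K^p]=p^{\pdeg K}$, and put $K^{p^\infty}=\bigcap_nK^{p^n}$.

\begin{mainthm}[Inseparability of division towers]\label{B}
Let $F$ be finitely generated over $\FF_p$, let $A$ be an abelian variety over $F$, and let $\sigma\in A(F)$ be generating. Choose points $\sigma_n\in A(\Fbar)$ for $n\geq1$ with $p\sigma_1=\sigma$ and $p\sigma_{n+1}=\sigma_n$. Put
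\[K=F^\sep(\sigma_1,\sigma_2,\dots),\qquad\kappa=K^{p^\infty}.\]
Then there are an abelian variety $A_0$ over $\kappa$ and a surjective homomorphism $A_{\Fbar}\to(A_0)_{\Fbar}$ taking $\sigma$ into $A_0(\kappa)$, such that
\[\trdeg(\Fbar/\kappa)\ \geq\ \pdeg K+\dim A-\dim A_0.\]
\end{mainthm}

Here $\pdeg K$ plays the role of the dimension of a fiber of the Betti map, and $\kappa$ that of the field of algebraic functions constant on such fibers.

\begin{rmk}
Several ideas come from earlier work. The use of infinitely $p$-divisible points goes back to \cite{AV,Hr}. Section~\ref{torsors} is a counterpart of Ax's theorem \cite{Ax}, in the principal bundle form of \cite{BCFN}. Kowalski \cite{Ko} has studied Ax--Schanuel statements for formal maps in characteristic $p$. Minimal reductions of torsors are due to Nori \cite{No}, and the unipotent group schemes below are those of Chai and Oort's theory of sustained $p$-divisible groups. Lemma~\ref{ladic} follows the method of Bashmakov and Ribet \cite{Ri}, and Lemma~\ref{curve} adapts the approach of Ambrosi \cite{Am}.
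\end{rmk}

\subsection{Obstructions to treating $p$-power torsion}
Applying Theorem~\ref{A} to $p^c\sigma$ extends it to torsion values whose orders have bounded $p$-part. When $\cA$ has $p$-rank zero, it covers all torsion values. We do not treat orders with unbounded $p$-part. The proof uses that a point of order prime to $p$ is infinitely $p$-divisible over its own field of definition. For a point of order $p$, this can fail even over the separable closure.

\subsection{Organization}
Section~\ref{background} fixes conventions and states the results we quote. Section~\ref{torsors} proves that certain torsors are Artinian. Section~\ref{kummer} shows that the torsor of division points has large structure group. Section~\ref{applications} combines the two to prove Theorems~\ref{B} and~\ref{A}.

\section{Background and conventions}\label{background}

\subsection{Fields}\label{fields}
We have $\pdeg F=\dim_F\Omega_F$, where $\Omega_F$ denotes absolute differentials. Assume this is finite. It is unchanged by finite extensions and by separable algebraic extensions, and it does not increase in algebraic extensions. For a finitely generated extension of a perfect field, it is the transcendence degree.

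For $F\subseteq F'$, let $\rk(F'/F)$ be the rank of $\Omega_F\otimes F'\to\Omega_{F'}$. If $F'/F$ is finite, then
\begin{equation}\label{rank}
\rk(F'/F)=\pdeg F-\dim\Omega_{F'/F},\qquad[F':FF'^p]=p^{\dim\Omega_{F'/F}}.
\end{equation}
Let $K$ be the union of a tower of finite extensions $F_n$ of $F$. Differentials commute with filtered colimits, so
\begin{equation}\label{limit}
\lim_n\rk(F_n/F)=\rk(K/F)\leq\pdeg K\leq\max_n\rk(F_{n+1}/F_n).
\end{equation}
If $K$ is separably closed, then $K^{p^\infty}$ is algebraically closed and is unchanged by finite extensions of $K$.

\subsection{Infinitesimal groups and their torsors}
Fix an algebraically closed field $\kappa$ of characteristic $p$. Groups are affine group schemes over $\kappa$. Subgroups are closed and defined over $\kappa$.

\subsubsection{Groups}
A \emph{Tate module} is a group $T_pG=\varprojlim G[p^n]$ with $G$ a connected $p$-divisible group. Its subgroups correspond to the submodules of the covariant Dieudonn\'e module of $G$. Hence every subgroup of a Tate module is a Tate module, and a finite one is trivial. Every subquotient has a finite subgroup with quotient a Tate module. Frobenius and multiplication by $p$ are injective on a Tate module.

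\begin{defi}
A \emph{Tate group} is a group with a finite central series whose successive quotients are subquotients of Tate modules.
\end{defi}

Subgroups and quotients of Tate groups are Tate groups. A Tate group $N$ is an inverse limit of finite connected groups, and we form quotients $N/H$ as limits of finite quotients. We say $H$ has \emph{finite index} if $N/H$ is finite. Let $N^{[n]}\subseteq N$ be the schematic image of the $n$-th power of the absolute Frobenius $\Fr$.

\begin{lem}\label{groups}
Let $N$ be a Tate group.
\begin{enumerate}
\item Each $N^{[n]}$ has finite index, and every subgroup of finite index contains some $N^{[n]}$.
\item For large $n$, Frobenius is injective on $N^{[n]}$.
\item The largest commutative quotient of $N$ killed by $p^r$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
The finiteness claims in (1) and (3) hold for subquotients of Tate modules and pass to extensions. A power of Frobenius kills any finite connected group, which completes (1). The kernels of the powers of Frobenius on $N$ have bounded order, as one sees on the central series. They therefore stabilize, which gives (2).
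\end{proof}

\subsubsection{Torsors}
Let $F\supseteq\kappa$ be a field with $\pdeg F<\infty$, and let $P$ be a right torsor over $F$ under a Tate group $N$. It has a unique point $x\in P(F^\perf)$. For $H\subseteq N$, the ring of $P/H$ is local, and its maximal ideal consists of nilpotent elements. So $P/H$ is Artinian exactly when this ideal is finitely generated. We write $F(H)$ for the residue field of $P/H$.

Let $F\subseteq F'\subseteq F^\perf$. The two pullbacks of $x$ to $F^\perf\otimes_{F'}F^\perf$ satisfy $x_2=x_1c_{F'}$ for a unique point $c_{F'}$ of $N$. Let $N_{F'}$ be the smallest subgroup containing $c_{F'}$. Its formation commutes with quotients of $N$. By descent, $xN_{F'}$ is an $N_{F'}$-torsor over $F'$, which we denote by $P_{F'}$.

\begin{lem}\label{basic}
With this notation:
\begin{enumerate}
\item $F(H)\subseteq F'$ if and only if $N_{F'}\subseteq H$.
\item If $F'/F$ is finite, then $N_{F'}$ has finite index in $N_F$.
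\item Let $H\subseteq S\subseteq N$. Then $P/H$ is Artinian if and only if both $P/S$ and the closed fiber of $P/H\to P/S$ are Artinian.
\item If, in (3), $P/H$ is Artinian and $F(H)=F(S)$, then $H$ has finite index in $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Both conditions in (1) say that $x_1$ and $x_2$ have the same image in $P/H$.

For (2), choose $n$ with $F'^{p^n}\subseteq F$. The $p^n$-th power map of $F^\perf\otimes_FF^\perf$ factors through $F^\perf\otimes_{F'}F^\perf$. So $c_F$ lies in $\Fr^{-n}(N_{F'})$, and hence $N_F^{[n]}\subseteq N_{F'}$.

Part (3) follows from the faithful flatness of $P/H\to P/S$. In (4), the closed fiber is a form of $S/H$ over $F(S)$. It is Artinian with residue field $F(S)$, so it is finite.
\end{proof}

\subsection{Abelian varieties and $p$-divisible groups}\label{quoted}
Let $\tau$ be a section of an abelian scheme $B$. The $1$-motive $[\ZZ\to B]$ with $1\mapsto\tau$ has a $p$-divisible group $M$, which is an extension
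\[0\to B[p^\infty]\to M\to\QQ_p/\ZZ_p\to0.\]
The fiber of $T_pM\to\ZZ_p$ over $1$ is $\varprojlim[p^n]^{-1}\tau$. Besides the Lang--N\'eron theorem and the Weil bounds, we use the following results.

\begin{enumerate}
\item[(R1)] Over a smooth variety, a $p$-divisible group with constant Newton polygon is isogenous to a completely slope divisible one. The slope filtration of the latter splits canonically over the perfection of the base. Its graded pieces become constant, and defined over $k$, on the universal pro-finite-\'etale cover \cite[Proposition 1.3, Corollary 1.10, Theorem 2.1]{OZ}.

\item[(R2)] Let $G,G'$ be isoclinic over a perfect field, of slopes $\lambda<\mu$, where \'etale groups have slope $0$. Then the sheaf $\underline{\Hom}(G,G')$ is the Tate module of a connected $p$-divisible group, whose isocrystal is the internal Hom of those of $G$ and $G'$ \cite[\S4.1]{CS}.

\item[(R3)] For an abelian variety $B$ over a finitely generated field of characteristic $p$ and a prime $\ell\neq p$, the Galois module $V_\ell B$ is semisimple with endomorphism algebra $\End(B)\otimes\QQ_\ell$ (Zarhin and Mori; see \cite{Za}).

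\item[(R4)] Let $B$ be an abelian scheme over a smooth curve over a finite field. The contravariant Dieudonn\'e functor $\DD$ is fully faithful up to isogeny \cite{BM}, and $\End(B[p^\infty])=\End(B)\otimes\ZZ_p$ \cite[Theorem 2.6]{dJ}. After shrinking the curve,
\[0\to\mathbf1\to\DD(M)\to\DD(B[p^\infty])\to0\]
is a sequence of overconvergent $F$-isocrystals \cite{Am}. The last term is semisimple as an overconvergent $F$-isocrystal \cite[Theorem 1.2]{Pal}.

\item[(R5)] Let $\mathcal D$ be a convergent sub-$F$-isocrystal of an overconvergent $F$-isocrystal with constant slopes on such a curve. Let $\overline{\mathcal D}$ be the smallest overconvergent subobject containing it. Then $\mathcal D$ and $\overline{\mathcal D}$ have the same first step, that of least slope, in their slope filtrations (Tsuzuki \cite{Ts}, D'Addezio \cite[Theorem 4.1.3]{DA}).
\end{enumerate}

\section{Artinian quotients of torsors}\label{torsors}

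Throughout this section, $F\supseteq\kappa$ satisfies $\pdeg F<\infty$, and $P$ is a torsor over $F$ under a Tate group $N$. The main result is Theorem~\ref{artinian}.

\subsection{The torsor itself}

\begin{prop}\label{normal}
Suppose that $N_F$ has finite index in $N$ and that the residue field $K$ of $P$ satisfies $K^{p^\infty}=\kappa$. Then $P$ is Artinian.
\end{prop}
\begin{proof}
By Lemma~\ref{basic}, we may replace $(F,N,P)$ by $(F',N_{F'},P_{F'})$ with $F'=F(N^{[n]})$. Taking $n$ large, we may assume that $N_F=N$ and that Frobenius is injective on $N$.

Let $R=\cO(P)$, with maximal ideal $\nn$. Let $\nn^{[p^n]}$ be the ideal generated by the $p^n$-th powers of elements of $\nn$. We show that the rings $R/\nn^{[p^n]}$ have bounded length, and that $\bigcap_n\nn^{[p^n]}=0$. Then $\nn^{[p^n]}=0$ for large $n$, so $R$ has finite length.

\emph{Bounded length.} Put $R_n=\cO(P/N^{[n]})$ and $F_n=F(N^{[n]})$. Thus $R_0=F$, $R=\bigcup R_n$, and $K=\bigcup F_n$. The Frobenius of $N/N^{[n+1]}$ factors as
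\[N/N^{[n+1]}\longrightarrow N/N^{[n]}\longrightarrow N/N^{[n+1]}.\]
The first map is the projection. The second is induced by $\Fr$ and is a closed immersion, because $\Fr$ is injective on $N$. Hence
\[R_n=F\cdot R_{n+1}^p,\]
as can be checked after trivializing $P$ over $F^\perf$. It follows that $F_n=FF_{n+1}^p$, that $R_n^{p^n}\subseteq F$, and that $R=F\cdot R^{p^n}$.

Let $d=\pdeg F$ and $e=\pdeg K$. By \eqref{rank} and \eqref{limit}, $[F_{n+1}:F_n]\geq p^{d-e}$ for large $n$. So there is a constant $C$ with
\[[F:F_n^{p^n}]=p^{nd}/[F_n:F]\leq Cp^{ne}\qquad\text{for all }n.\]
The $p^n$-th power map induces a ring map $K\to R/\nn^{[p^n]}$, which sends $F_n$ into $F$. Its image and $F$ generate $R/\nn^{[p^n]}$. So this ring has dimension at most $[F:F_n^{p^n}]$ as a vector space over $K^{p^n}$. Its residue field $K$ has dimension $p^{ne}$ over $K^{p^n}$. Its length is therefore at most $C$.

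\emph{The intersection is zero.} The point $x\in P(K)$ identifies $R\otimes_FK$ with $\cO(N)\otimes_\kappa K$. The ideal $\nn^{[p^n]}\otimes K$ is generated by $p^n$-th powers. As a $K$-subspace of $\cO(N)\otimes_\kappa K$, it is thus defined over $K^{p^n}$. Put $J=\bigcap_n\nn^{[p^n]}$. The subspace $J\otimes K$ is defined over every $K^{p^n}$, so its smallest field of definition is contained in $K^{p^\infty}=\kappa$.

Consequently there is a nonempty closed $\kappa$-subscheme $V\subseteq N$ such that $xV$ is the base change of the $F$-scheme $\Spec R/J$. Over $F^\perf\otimes_FF^\perf$ we get $x_1V=x_2V=x_1c_FV$. So $c_F$ lies in the stabilizer of $V$ under left translation, which is a subgroup of $N$ defined over $\kappa$. Since $N_F=N$, the stabilizer is $N$. Hence $V=N$ and $J=0$.
\end{proof}

\subsection{Central subgroups}
Proposition~\ref{normal} applies to $P/H$ when $H$ is normal. The next result allows us to pass to other subgroups.

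\begin{prop}\label{central}
Suppose $N_F=N$. Let $Z\subseteq S\subseteq N$, where $S$ is normal and $Z$ is a Tate module central in $N$. Put $K=F(S)$ and $H=N_K$. Assume that $K^{p^\infty}=\kappa$, that $H\cap Z=1$, and that $HZ$ has finite index in $S$. Then $Z=1$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to $S=H\times Z$ and $P/S=\Spec K$.}
Choose a normal subgroup $O\subseteq N$ of finite index with $S\cap O\subseteq HZ$. The field $F(OH)$ is a finite extension of $F$ inside $K$. By Proposition~\ref{normal}, $P/S$ is Artinian. So there is a normal subgroup $O'$ of finite index such that $F_1=F(O'S)$ contains $F(OH)$ and the maximal ideal of $P/S$ is generated by functions on $P/O'S$.

The group $N_1=N_{F_1}$ has finite index in $N$, and $H\subseteq N_1\subseteq OH$. Therefore $S\cap N_1=H\times(Z\cap N_1)$. The closed fiber of $P/S\to P/O'S$ is $\Spec K$, and it contains $P_{F_1}/(S\cap N_1)$ as a nonempty closed subscheme. Finally, if $Z\cap N_1=1$, then $Z$ is finite and hence trivial. We may thus replace $(F,N,S,Z)$ by $(F_1,N_1,S\cap N_1,Z\cap N_1)$.

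\emph{Step 2: $H$ is normal in $N$.}
Write $Z$ additively. Let $\chi\colon N\times H\to Z$ send $(u,h)$ to the $Z$-component of $u^{-1}hu\in H\times Z$. This is a morphism of $\kappa$-schemes and a homomorphism in $h$. We must show that $\chi=0$.

As an $S$-torsor over $K$, the scheme $P$ is $xH\times Z$. Let $f\colon P\to Z$ be the projection. From $yhu=yu\cdot u^{-1}hu$ we obtain $f(yhu)=f(yu)+\chi(u,h)$. Since $c_K$ lies in $H$, this gives
\begin{equation}\label{cobound}
\chi(u,c_K)=f(x_2u)-f(x_1u).
\end{equation}
The map $u\mapsto f(xu)$ is a morphism from $N$ to $Z$ over the perfect field $F^\perf$. It commutes with absolute Frobenius, so it sends $N^{[m]}$ into $Z^{[m]}$. The points $h$ with $\chi(N^{[m]},h)\subseteq Z^{[m]}$ form a closed $\kappa$-subgroup of $H$, and by \eqref{cobound} this subgroup contains $c_K$. As $H=N_K$, we conclude that
\[\chi(N^{[m]},H)\subseteq Z^{[m]}\qquad\text{for all }m.\]

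Fix $r$. By Lemma~\ref{groups}, for large $m$ the group $H^{[m]}$ has trivial image in the largest commutative quotient of $H$ killed by $p^r$. Then $\chi(N^{[m]},H^{[m]})\subseteq p^rZ^{[m]}$. Now $\Fr^m\circ\chi=\chi\circ\Fr^m$, and $\Fr^m$ is a semilinear isomorphism of groups from $Z$ to $Z^{[m]}$. So $\chi$ takes values in $p^rZ$. This holds for every $r$, and hence $\chi=0$.

\emph{Step 3.} The scheme $P/H=\Spec K\times Z$ is now a torsor under $N/H$ with residue field $K$. By Proposition~\ref{normal} it is Artinian. So $Z$ is finite, and therefore trivial.
\end{proof}

\subsection{Arbitrary subgroups}

\begin{thm}[Artinian quotients]\label{artinian}
Suppose $N_F=N$. Let $H\subseteq N$ be a subgroup such that $K=F(H)$ satisfies $K^{p^\infty}=\kappa$. Then $P/H$ is Artinian.
\end{thm}
\begin{proof}
We induct on the length $c$ of a central series $N=N_0\supseteq\dots\supseteq N_c=1$ as in the definition of a Tate group. The case $c=0$ is trivial. Put $Z=N_{c-1}$. By Lemma~\ref{basic}, we may replace $H$ by $N_K$, which does not change $K$.

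Let $S$ be any subgroup containing $HZ$. The inductive hypothesis for $N/Z$ applies to both $S$ and $N_{F(S)}Z$. Using Lemma~\ref{basic}(4), we get
\begin{equation}\label{index}
P/S\text{ is Artinian, and }N_{F(S)}Z\text{ has finite index in }S.
\end{equation}

Put $K'=F(HZ)$. We claim that $Z'=N_{K'}\cap Z$ has finite index in $Z$. Choose $Z'\subseteq Z''\subseteq Z$ with $Z''/Z'$ finite and $Z/Z''$ a Tate module. To prove the claim we may divide by $Z''$, which preserves \eqref{index}. Then $Z$ is a Tate module, $N_{K'}\cap Z=1$, and we must show $Z=1$.

Set $S_j=HZN_j$ and $K_j=F(S_j)$. Then $S_{j+1}$ is normal in $S_j$, and
\[F=K_0\subseteq K_1\subseteq\dots\subseteq K_c=K'.\]
Suppose $N_{K_{j+1}}\cap Z=1$. Apply Proposition~\ref{central} over $K_j$ to the groups
\[Z\cap N_{K_j}\ \subseteq\ S_{j+1}\cap N_{K_j}\ \subseteq\ N_{K_j}.\]
The middle group is normal because $N_{K_j}\subseteq S_j$. The corresponding residue field is $K_{j+1}\subseteq K$, and the finite index hypothesis follows from \eqref{index} for $S_{j+1}$. We obtain $N_{K_j}\cap Z=1$. Descending to $j=0$ proves the claim.

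Return to the original group. The closed fiber of $P/H\to P/HZ$ is a torsor over $K'$ under $HZ/H$, with residue field $K$. Its smallest structure group is $N_{K'}/H$, which has finite index by the claim. This fiber is Artinian by Proposition~\ref{normal}, and $P/HZ$ is Artinian by \eqref{index}. Lemma~\ref{basic}(3) finishes the proof.
\end{proof}

\section{Kummer theory along a fibration}\label{kummer}

Let $Y\to Y_0$ be a smooth surjective morphism, with geometrically connected fibers, of smooth varieties over a finite field. Let $F\supseteq F_0$ be the function fields, and put
\[\kappa=\overline{F_0}\subseteq\Fbar,\qquad L=F^\sep\kappa,\qquad\Gamma=\Gal(F^\sep/F)=\Gal(L/FF_0^\perf).\]
Let $B\neq0$ be an abelian scheme over $Y$ with a section $\tau$. Let $B_{\mathrm{cst}}\subseteq B(F\kappa)$ be the image of the $\kappa$-points of the $F\kappa/\kappa$-trace. In this section we assume:
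\begin{equation}\label{free}
\text{no nonzero }f\in\End(B)\text{ satisfies }f(\tau)\in B_{\mathrm{cst}}.
\end{equation}
This forces the fibers of $Y\to Y_0$ to have positive dimension.

\subsection{Restriction to a curve}

\begin{lem}\label{ladic}
There is a smooth curve $C$ over a finite field, mapping to a closed fiber of $Y\to Y_0$, such that no nonzero endomorphism of $B_C$ kills $\tau_C$.
\end{lem}
\begin{proof}
Fix $\ell\neq p$ and put $V=V_\ell B$. The $\ell$-power division points of $\tau$ give a representation $\Gamma\to T_\ell B\rtimes\GL(T_\ell B)$. Let $\Pi$ be its image, and let $\Pi_0$ be the image of $\Gamma_0=\Gal(L/F\kappa)$. We first show that the translations in $\Pi_0$ span $V$.

Their span is $\Gamma$-stable. If it is not $V$, then by (R3) some nonzero $f\in\End(B)\otimes\ZZ_\ell$ kills it. The Kummer class of $f(\tau)$ in $H^1(\Gamma_0,V)$ is then inflated from a $\Gamma$-invariant class in $H^1(G_0,V)$, where $G_0$ is the image of $\Gamma_0$ in $\GL(V)$. By Lazard's comparison theorem \cite{La}, $H^1(G_0,V)$ embeds in $H^1(\mathfrak g_0,V)$, where $\mathfrak g_0\subseteq\End(V)$ is the Lie algebra. The latter is a subquotient of $\Hom(\mathfrak g_0,V)$, which is pure of nonzero weight and so has no invariant subquotient. Thus the Kummer class vanishes.

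By the Lang--N\'eron theorem, $B(F\kappa)/B_{\mathrm{cst}}$ is finitely generated. So $f(\tau)=0$ in $(B(F\kappa)/B_{\mathrm{cst}})\otimes\QQ_\ell$. But evaluation at $\tau$ embeds $\End(B)$ in $B(F\kappa)/B_{\mathrm{cst}}$ by \eqref{free}, and it stays injective after tensoring with $\QQ_\ell$. This is a contradiction.

Next, $\Pi/\Pi_0$ is a quotient of $\pi_1(Y_0)$. So the fundamental group of every geometric fiber maps into $\Pi_0$. The Frattini subgroup of the compact $\ell$-adic Lie group $\Pi_0$ is open \cite[\S10.6]{Se}. Choose an open normal subgroup $\Pi'\subseteq\Pi$ whose intersection with $\Pi_0$ lies in it, and consider the cover of $Y$ with group $\Pi/\Pi'$. The number of components of its geometric fibers over $Y_0$ is constant on a dense open set. Over a closed point of that set, the fundamental group of the geometric fiber surjects onto $\Pi_0\Pi'/\Pi'$. By Bertini's theorem, so does that of some smooth curve in this fiber. It then surjects onto $\Pi_0$.

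Take for $C$ a model of this curve over a finite field. An endomorphism of $B_C$ that kills $\tau_C$ kills the translations in $\Pi_0$, so it is zero.
\end{proof}

\begin{lem}\label{curve}
Let $C$ be as in Lemma~\ref{ladic}. Then no proper $p$-divisible subgroup of $M_C$ surjects onto $\QQ_p/\ZZ_p$.
\end{lem}
\begin{proof}
Shrink $C$ so that (R4) and (R5) apply. Suppose $M_1$ is such a subgroup. Then $\mathcal D=\DD(M_C/M_1)$ is a nonzero subobject of $\DD(M_C)$ with $\mathcal D\cap\mathbf1=0$. The subobject $\mathbf1$ has rank one and slope $0$, the least possible slope. By (R5), it does not lie in $\overline{\mathcal D}$. So $\overline{\mathcal D}$ embeds in $\DD(B_C[p^\infty])$, and by (R4) its image is a direct summand.

The projector onto this summand lifts to a map $\DD(B_C[p^\infty])\to\DD(M_C)$. By (R4), some nonzero $f\in\End(B_C)\otimes\ZZ_p$ therefore extends to a map $M_C\to B_C[p^\infty]$. This means that $f$ kills the Kummer class of $\tau_C$. As $B(C)$ is finitely generated, $f(\tau_C)=0$ in $B(C)\otimes\ZZ_p$. So evaluation at $\tau_C$ is not injective on $\End(B_C)$, contrary to the choice of $C$.
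\end{proof}

\subsection{The infinitesimal structure group}\label{structure}
We now also assume that $B[p^\infty]$ is completely slope divisible, and that $\tau(y)=0$ at some closed point $y\in Y$, with residue field $\FF_q$. Both can be arranged by shrinking $Y$ and $Y_0$, applying an isogeny, and multiplying $\tau$ by a nonzero integer. These operations preserve \eqref{free}.

Let $G=M_y\otimes k=\bigoplus_\lambda G_\lambda$ be the decomposition by slopes. Write $G^0$ for the connected part and $G^\et=G_0$ for the \'etale part. By (R1), the graded group of the slope filtration of $M$ is identified over $F^\sep$ with $G$. This gives a semilinear action of $\Gamma$ on $G$. A suitable Frobenius element $\gamma\in\Gamma$ at $y$ acts through the $\FF_q$-structure $M_y$.

Let $P$ be the $L$-scheme of filtered isomorphisms $G\to M$ that induce this identification. It has a point over $L^\perf=\Fbar$. So it is a torsor under
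\[\cN=1+\bigoplus_{\lambda<\mu}\underline{\Hom}(G_\lambda,G_\mu),\]
which is a Tate group over $\kappa$ by (R2). The elements of $\cN$ acting trivially on $B_y[p^\infty]$ form a normal subgroup
\[\cV=\underline{\Hom}(\QQ_p/\ZZ_p,G^0)=T_pG^0.\]
Put $N=\cN_L$. This subgroup is canonically defined, so it is $\Gamma$-stable.

\begin{prop}\label{large}
The group $N$ contains $p^c\cV$ for some $c$.
\end{prop}
\begin{proof}
Let $\cZ=\{v\in\cV:p^cv\in N\}$ for $c$ large. It is independent of $c$ and stable under $N$ and $\Gamma$. We have $\cZ=T_pG'$ for a $p$-divisible subgroup $G'\subseteq G^0$. Such a subgroup is determined by a sub-isocrystal. By the Dieudonn\'e--Manin theorem, it is therefore graded by slopes and defined over $k$. We must show that $G'=G^0$.

Since $\tau(y)=0$, there is a $\gamma$-invariant $\varepsilon_0\in T_pG^\et$ lying over $1\in\ZZ_p$. Let $\cU\subseteq\cN$ be its stabilizer, so that $\cN=\cV\rtimes\cU$. The map
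\[z\colon N\to\cV/\cZ,\qquad u\mapsto u\varepsilon_0-\varepsilon_0\]
is a $\gamma$-equivariant crossed homomorphism. It factors through the image $N'$ of $N$ in $\cU$.

We claim that $z=0$. The group $N$ acts trivially on the graded pieces of the slope filtration of $\cV/\cZ$. If $z\neq0$, it thus induces a nonzero homomorphism from $N'$ to some $T_p(G_\mu/G'_\mu)$. Restrict this to the last step of the standard central series of $\cU$ on which it is nonzero. We obtain a nonzero $\gamma$-equivariant map to $T_p(G_\mu/G'_\mu)$ from a subgroup of a sum of sheaves $\underline{\Hom}$ between slope pieces of $B_y[p^\infty]$.

The induced map of isocrystals is nonzero. It descends to $k$ by Dieudonn\'e--Manin, and then to $\FF_q$ by equivariance. By (R2), the eigenvalues of Frobenius on its source are ratios of Frobenius eigenvalues of $B_y$, so they have absolute value $1$. On its target they have absolute value $q^{1/2}$. This is impossible, and the claim follows.

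So $N$ fixes $\varepsilon_0$ modulo $\cZ$. As $N$ and $\cZ$ are $\Gamma$-stable, the same holds for every element of the saturated $\ZZ_p$-submodule $\Lambda\subseteq T_pG^\et$ generated by $\Gamma\varepsilon_0$. Hence
\[G_1'=G'\oplus(\Lambda\otimes\QQ_p/\ZZ_p)\subseteq G\]
is stable under both $N$ and $\Gamma$. Being graded and $\Gamma$-stable, it defines by (R1) a $p$-divisible subgroup $M_1\subseteq M$ over $Y^\perf$, which surjects onto $\QQ_p/\ZZ_p$. Stability under $N$ means that the generic fiber of $M_1$ descends to $L$. Stability under $\Gamma$ then descends it to $FF_0^\perf$.

This last field is the function field of the normal scheme $Y_\infty=Y\times_{Y_0}Y_0^\perf$. The ideal of $M_1[p^n]$ is a subbundle of $\cO(M[p^n])$ over $Y^\perf$. Its local coordinates in the Grassmannian are integral over $Y_\infty$ and lie in its function field, so they are regular on $Y_\infty$. Thus $M_1$ descends to $Y_\infty$.

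Every closed fiber of $Y\to Y_0$ lifts to $Y_\infty$. We may therefore restrict $M_1$ to the curve $C$, and Lemma~\ref{curve} gives $M_1=M$. In particular, $G'=G^0$.
\end{proof}

\section{Applications to torsion values}\label{applications}

\subsection{Division towers}

\begin{proof}[Proof of Theorem~\ref{B}]
The field $\kappa$ is algebraically closed. Among the surjections $A_{\Fbar}\to(A_0)_{\Fbar}$ with $A_0$ defined over $\kappa$ and $\sigma$ mapping into $A_0(\kappa)$, choose one with $\dim A_0$ maximal. Complete it to an isogeny $A_{\Fbar}\to B\times(A_0)_{\Fbar}$. Let $\tau$ and $\tau_n$ be the images of $\sigma$ and $\sigma_n$ in $B$. The point $\tau$ is generating.

Replacing $F$ by a finite extension changes neither $\kappa$ nor $\pdeg K$. So we may assume that $B$ and $A\to B$ are defined over $F$, and that $F$ is a regular extension of a finitely generated field $F_0$ with $\overline{F_0}=\kappa$. Put $L=F^\sep\kappa\subseteq K$ and
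\[d=\pdeg L=\trdeg(\Fbar/\kappa).\]
We must show that $\pdeg K\leq d-\dim B$. This is clear if $B=0$, so assume $B\neq0$.

We check \eqref{free}. Suppose that $f\neq0$ and that $f(\tau)$ is the image of a $\kappa$-point $t$ of the trace $B_0$. Then $t$ is not torsion, since $\tau$ is generating. The trace map has finite kernel, so some homomorphism $h\colon B_{\Fbar}\to(B_0)_{\Fbar}$ takes $\tau$ to a nonzero multiple of $t$. Its image is the closure of the multiples of $h(\tau)$. This is a nonzero abelian variety defined over $\kappa$, and the quotient $A_0\times h(B)$ contradicts maximality.

After spreading out, we are in the situation of Section~\ref{kummer}. We make the normalizations of Section~\ref{structure}, applying them also to the $\tau_n$. These points still lie in $B(K)$.

Let $T_n$ be the connected component of the $L$-scheme $[p^n]^{-1}\tau$ that contains $\tau_n$, and let $T=\varprojlim T_n$. The sequence $(\tau_n)$ defines an element $\varepsilon\in T_pG^\et$ over $1$. If $\cN_\varepsilon$ denotes its stabilizer, then $T=P/\cN_\varepsilon$. The residue field $L_\infty$ of $T$ lies between $L$ and $K$, so $L_\infty^{p^\infty}=\kappa$.

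By Theorem~\ref{artinian}, the closed subscheme $P_L/(N\cap\cN_\varepsilon)$ of $T$ is Artinian. By Proposition~\ref{large}, it is the preimage of a closed subscheme of the finite scheme $T_c$, so its ideal is finitely generated. Hence $T$ is Artinian.

For all large $n$, the maximal ideal of $T$ is therefore generated by that of $T_n$. Let $L_n$ be the residue field of $T_n$. The fiber of $T$ over $\Spec L_n$ is reduced, and so is the fiber of $T_{n+1}$, by faithful flatness. Thus $\Spec L_{n+1}$ is a torsor over $L_n$ under the connected part of $B[p]$. This gives $\dim\Omega_{L_{n+1}/L_n}=\dim B$. By \eqref{rank} and \eqref{limit},
\[\pdeg K\leq\pdeg L_\infty\leq d-\dim B.\qedhere\]
\end{proof}

\subsection{Torsion loci over $\overline\FF_p$}
For a section $\sigma$ over a variety $Y$ and an integer $N\geq1$, let $Y[N]$ be the reduced locus where $N\sigma=0$. A sequence of subvarieties is \emph{generic} if every proper closed subset of $Y$ contains only finitely many of its terms.

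\begin{thm}[Structure of torsion loci]\label{loci}
Let $Y$ be a variety over $k$, and let $\sigma$ be a generating section of an abelian scheme $\cA\to Y$ of relative dimension $g$. Let $(Z_i)$ be a generic sequence, where $Z_i$ is an $m$-dimensional irreducible component of $Y[N_i]$ and $p\nmid N_i$.

Then there are a finite cover $Y'$ of a dense open subset of $Y$, a dominant map $\pi\colon Y'\to Y_0$, a pair $(\cA_0,\sigma_0)$ over $Y_0$ of relative dimension $g_0$, and a surjection $\cA_{Y'}\to\pi^*\cA_0$ taking $\sigma$ to $\sigma_0$, such that
\begin{equation}\label{dim}
\dim Y-\dim Y_0\geq m+g-g_0.
\end{equation}
Moreover, every $Z_i$ with $i$ large is dominated by a subvariety of a fiber of $\pi$.
\end{thm}
\begin{proof}
Over $Z_i$, the section $\sigma$ has the compatible system of $p^n$-th roots $(p^{-n}\bmod N_i)\,\sigma$. These lift $Z_i$ isomorphically into the finite flat $Y$-schemes $[p^n]^{-1}\sigma$. Each of those schemes has finitely many irreducible components. A diagonal argument gives reduced components $Y_n\subseteq[p^n]^{-1}\sigma$, forming a tower, each containing the lifts of infinitely many $Z_i$.

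These lifts are dense in $Y_n$. So one of them has a smooth point at which $Y_n$ is smooth and whose image is a smooth point of $Y$. There the differential of $Y_n\to Y$ has rank at least $m$. Hence $\rk(k(Y_n)/k(Y))\geq m$ for all $n$.

Descend $Y$, $\cA$, and $\sigma$ to a finite field, and apply Theorem~\ref{B} to the generic points of the $Y_n$. By \eqref{limit}, $\pdeg K\geq m$. Spreading out the conclusion gives $Y'$, $\pi$, and $(\cA_0,\sigma_0)$, where the function field of $Y_0$ has algebraic closure $\kappa$. It also gives \eqref{dim}.

Enlarging the cover and shrinking the open set, we may assume that $\cA_{Y'}$ has constant $p$-rank and that our surjection is part of an isogeny $\cA_{Y'}\to\mathcal B\times\pi^*\cA_0$. Let $\tau$ be the image of $\sigma$ in $\mathcal B$. For large $i$, choose $y'\in Y'(k)$ whose image lies on $Z_i$ and on no other component of $Y[N_i]$.

On the fiber of $\pi$ through $y'$, we have $N_i\sigma_0=0$. Inside this fiber, the condition $N_i\tau=0$ is given locally by $g-g_0$ equations. By \eqref{dim}, it has a component $Z'$ through $y'$ of dimension at least $m$. On $Z'$, the section $N_i\sigma$ lies in the kernel of the isogeny, so it is torsion. It vanishes at $y'$ and the $p$-rank is constant, so it vanishes on $Z'$. The image of $Z'$ in $Y$ is thus an irreducible subset of $Y[N_i]$ of dimension at least $m$. By the choice of $y'$, it is dense in $Z_i$.
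\end{proof}

\subsection{Torsion values over arbitrary fields}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume $g\geq1$. Spread $(X,\cA,\sigma)$ out to a dominant morphism $Y\to W$ of varieties over $k$, with $k(W)\subseteq k'$ and $X=Y\times_W\Spec k'$. Consider the components of the loci $Y[N]$, for $p\nmid N$, that dominate $W$. By hypothesis, their union is dense in $Y$, and none of them is $Y$ itself. Since $Y$ has only countably many closed subsets, there is a generic sequence $(Z_i)$ of such components with a common dimension $m\geq\dim W$.

Apply Theorem~\ref{loci}, and let $Z_i'\subseteq\pi^{-1}(t_i)$ dominate $Z_i$. The $Z_i'$ are dense in $Y'$, so the points $t_i$ are dense in $Y_0$. The closure of the image of $Y'\to Y_0\times W$ contains every $\{t_i\}\times W$. This map is therefore dominant.

Take $X_0=Y_0$, and let $X'$ be a reduced irreducible component of $Y'\times_W\Spec k'$. It is generically finite over $X$, and it dominates both $X$ and $X_0\otimes_kk'$. Finally, \eqref{dim} gives
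\[\dim X-\dim X_0=\dim Y-\dim W-\dim Y_0\geq(m-\dim W)+g-g_0\geq g-g_0.\qedhere\]
\end{proof}

\end{document}
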